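\documentclass[english,twoside]{amsart}
\usepackage{amssymb}
\newtheorem{statement}{}
\newcommand{\ep}{\hspace*{\fill}$\lozenge$}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}

\title{Kernels of Lawrence and Jones representations at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20F36; Secondary 32G20, 32S40, 22E40}
\keywords{Braid Group, Lawrence--Krammer Representation, Jones Representation, Thin Group}

\begin{document}

\begin{abstract}
The integrality criterion of P.~Deligne and G.~D.~Mostow is extended from
Euler integrals to two-dimensional Selberg integrals with any number of
marked points. Under the criterion, R.~J.~Lawrence's two-point
representation has discrete image, and its kernel is normally generated by
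explicit powers of twists. The resulting quotients of braid groups are
linear over the integers and act properly on Euclidean spaces. In
particular, finite presentations are found for two Jones images, on six and
on seven strings, and both are shown to be thin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the kernel of a homological braid
representation whose parameters are roots of unity. Certain powers of twists
always lie in this kernel. The problem is to decide whether they generate it,
and whether the image is arithmetic.

For the Burau representation the first question goes back to C.~Squier
\cite{Squier}. The positive answers rest on the work of P.~Deligne and
G.~D.~Mostow \cite{DM,Mostow} and of W.~Thurston \cite{Thurston}: if the
exponents of an Euler integral satisfy an integrality condition, its periods
identify an orbifold of point configurations with a ball quotient. For the
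consequences for Burau kernels, cf.~\cite{FunarKohno,Dlugie}. On the other
hand, T.~N.~Venkataramana has shown that the Burau image is arithmetic once
the number of strings is large \cite{Venkataramana}.

R.~J.~Lawrence \cite{Lawrence} replaced the point of integration by a
configuration of points. For two points one obtains the Lawrence--Krammer
module and, at special parameters, the Jones representation of shape
$(n-2,2)$, cf.~\cite{Bigelow}. Its period domain has a much larger dimension
than the space of configurations, so the covering argument of Deligne and
Mostow does not apply. The closest earlier work known to us is that of
B.~Deroin and J.~March\'e \cite{DeroinMarche}, who recognised several
Fibonacci representations as uniformisations by the ball, and that of
P.~Godfard \cite{Godfard} on Hodge structures for quantum representations.

We prove an integrality criterion for the two-point module,
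thm.~(\ref{Main}), which determines the kernel completely. Write $T_k$ for the
full twist of the first $k$ strings. Three of its consequences are these.
\begin{itemize}
\item The projective Jones representation of $B_7$ of shape $(5,2)$ at a
primitive tenth root of unity has its kernel normally generated by
$\sigma_1^5,\ T_4^5,\ T_5^{10},\ T_6^5,\ T_7$.
\item For $B_6$, the shape $(4,2)$ and a primitive eighth root of unity, the
normal generators are $\sigma_1^8,\ T_3^8,\ T_4^4,\ T_5^8,\ T_6$.
\item The mapping class group of the sphere with seven marked points, modulo
sixth powers of half twists, is a discrete subgroup of $PU(11,4)$ and is
linear over $\Z$.
\end{itemize}
The two Jones images are Zariski dense and of infinite index in their
arithmetic groups. They are virtually the fundamental groups of closed
aspherical K\"ahler manifolds of complex dimension five and four.

As with the condition of Deligne and Mostow, our condition is a sufficient
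one and its solutions are sparse. We do not determine the kernel for the
remaining parameters.

The proof uses the Hodge numbers of the module, which are $(1,d,h)$ with $d$
the dimension of the moduli space. In this situation the tangent space of the
period map fills the whole negative part of the intersection form. We verify
this on an orbifold completion and then study the norm of a Hodge component of
a flat vector as a Morse function. The idea of using such a function is taken
from S.~Filip's treatment of variations of weight three over curves
\cite{Filip}. It is akin to the graph property of complete spacelike surfaces
used in \cite{CTT}.

\section{The two-point module and its Hodge numbers}
\label{SectionHodge}

We write $e(x)=\exp(2\pi ix)$. Throughout, $\mu_1,\ldots,\mu_N$ and $\gamma$
are rational numbers with
\begin{equation}\label{Weights}
0<\gamma<\tfrac12,\qquad \gamma\leq\mu_i<1,\qquad \sum_i\mu_i=2+2\gamma .
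\end{equation}
The index $i$ is called {\em resonant} if $\mu_i=\gamma$. We set $d=N-3$ and
$\mu_S=\sum_{i\in S}\mu_i$. In this section $N\geq4$, and afterwards
$N\geq5$.

Let $p_1,\ldots,p_N\in\PP^1$ be distinct. We regard $\PP^2$ as the space of
unordered pairs $\{x,y\}$ in $\PP^1$. The double points form a conic $Q=0$.
The pairs containing $p_i$ form a line $\ell_i=0$, tangent to the conic at
$c_i=\{p_i,p_i\}$. Away from the $c_i$ these curves have normal crossings.
Let $U$ be their complement. With the Euler form $\Omega$ of $\PP^2$ we put
$$
\omega=Q^{\gamma-1/2}\prod_i\ell_i^{-\mu_i}\,\Omega
=(x-y)^{2\gamma}\prod_i(x-p_i)^{-\mu_i}(y-p_i)^{-\mu_i}\,dx\wedge dy .
$$
This is a form with values in a rank one local system $L$ of finite order.
Lawrence's module is $H=H^2(U,L)$, and we work with
$$
V=\mbox{Image}\,\bigl(H^2_c(U,L)\rightarrow H^2(U,L)\bigr).
$$

The space $V$ is an eigenspace in the interior cohomology of a cyclic covering
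of $U$. It therefore has a decomposition $V^{2,0}\oplus V^{1,1}\oplus V^{0,2}$,
orthogonal for the Hermitian intersection form $\langle\ ,\ \rangle$. The form
is negative on $V^{1,1}$ and positive on the other two summands. The space
$V^{2,0}$ consists of the square integrable holomorphic forms.

Let $M=M_{0,N}$ be the moduli space of the $p_i$, let $\Sigma$ be the group of
permutations preserving the weights, and let $G$ be the group of mapping
classes of the marked sphere preserving the weights. Then $G$ is the orbifold
fundamental group of $M/\Sigma$. The spaces $V$ form a polarised variation of
Hodge structure, defined up to a twist of rank one and finite order, and we
obtain
$$
\rho\in\Hom(G,PU(V)).
$$

\begin{statement}\label{Dimension}
$H^k(U,L)=0$ for $k\neq2$, and $\dim H=\binom{N-1}{2}$. This holds for all
real parameters with $\sum\mu_i=2+2\gamma$ and $\mu_i,2\gamma\notin\Z$.
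\end{statement}
The surface $U$ is affine, its Euler characteristic is $\binom{N-1}2$, and
$H^0=0$. So it suffices to see that $H^1$ vanishes on the double covering by
ordered pairs. This covering fibers over the punctured $x$-sphere, and its
$H^1$ is the space of invariants in the first cohomology of the fiber. All
$N+1$ local monodromies on the fiber are nontrivial. Hence that cohomology has
a nondegenerate intersection form and is spanned by arcs $\delta_i$ from $x$ to
$p_i$. Moving $x$ around $p_i$ gives a pseudo-reflection with fixed hyperplane
$\delta_i^\perp$, cf.~\cite{DM}, \S\S2, 9, 12. Thus there are no invariants.
\ep

We resolve the tangency at each $c_i$ by two blow-ups, with exceptional curves
$E_i'$ and $E_i$. The result is a surface $P$ in which $D=P\setminus U$ has
normal crossings. A form with exponent $\alpha$ along $\ell_i$ and $\beta$
along $Q$ has exponents
\begin{equation}\label{Exponents}
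\alpha+\beta+1\ \mbox{ along }E_i',\qquad 2\alpha+2\beta+2\ \mbox{ along }E_i .
\end{equation}
All exponents of $\omega$ exceed $-1$, so $\omega\in V^{2,0}$. If $i$ is
resonant, $L$ has trivial monodromy around $E_i$, and there is a residue map
$\Res_i$ from $H$ to the first cohomology of the open part of $E_i$. It
vanishes on $V$, and on every class vanishing near $c_i$.

\begin{statement}\label{Residues}
\begin{enumerate}
\item $\dim V^{2,0}+\dim V^{1,1}\leq N-2$.
\item $h=\dim V^{0,2}$ is the dimension of the space of ternary forms of
degree $N-4$ vanishing at the resonant points $c_i$.
\item If $i$ is resonant, $\Res_i\neq0$. If $N\geq5$ and $j\neq i$ is resonant
too, $\Res_i$ is nonzero on $\Ker(\Res_j)$.
\end{enumerate}
\end{statement}
For a ternary form $F$ of degree $N-4$ consider
$$
\eta_F=F\,Q^{-\gamma-1/2}\prod_i\ell_i^{\mu_i-1}\,\Omega ,
$$
which has values in the complex conjugate system $\bar L$. By
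eqn.~(\ref{Exponents}) its exponent along $E_i$ is at least
$2(\mu_i-\gamma)-1$, and all its other exponents exceed $-1$. So $\eta_F$ is
logarithmic. It has a residue along $E_i$ exactly if $i$ is resonant and
$F(c_i)\neq0$. Logarithmic forms with unitary coefficients inject into
cohomology \cite{Timmerscheidt}, both on $P$ and on $E_i$. This gives (3).
Every square integrable holomorphic form with values in $\bar L$ is some
$\eta_F$, which gives (2).

The conjugates of the $\eta_F$ span a subspace $E\subset H$ of dimension
$\binom{N-2}2$ with $E\cap V=V^{0,2}$. Therefore
$\dim V-h\leq\dim H-\dim E=N-2$.
\ep

\begin{statement}\label{Torelli}
The Hodge numbers of $V$ are $(1,d,h)$, and at every point of $M$ the
derivative of the period map
$$
\theta:TM\rightarrow\Hom(V^{2,0},V^{1,1})
$$
is an isomorphism.
\end{statement}
By (\ref{Residues}) it is enough to show that $\theta_\xi\omega=0$ implies
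$\xi=0$. Let $\mathcal L$ be the canonical extension of $L$ to $P$. The image
of $\theta_\xi\omega$ in
$$
\mbox{Gr}^1_FH=H^1(P,\Omega^1(\log D)\otimes\mathcal L)
$$
is the contraction of $\omega$ with the Kodaira--Spencer class
$\kappa(\xi)\in H^1(P,T(-\log D))$, cf.~\cite{Katz}, \S1.4.

We restrict to $P^0=\PP^2\setminus\{c_1,\ldots,c_N\}$. There the exponents of
$\omega$ lie in $(-1,0)$, so $\omega$ generates
$\Omega^2(\log D)\otimes\mathcal L$. Contraction with $\omega$ is then an
isomorphism of sheaves, and $\kappa(\xi)$ vanishes on $P^0$.

Now $\kappa(\xi)$ is the coboundary of the normal displacement of the curves,
in which the conic rests and the lines move according to $\xi$. This
displacement is thus induced by a holomorphic vector field on $P^0$. The field
extends to $\PP^2$ by Hartogs' theorem. Being tangent to the conic, it comes
from a vector field on $\PP^1$. Hence $\xi=0$ in $TM$.
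\ep

We denote by $s$ the period map to $\PP(V)$ given by the line $V^{2,0}$, and
also a local generator of this line. For $\langle s,s\rangle=1$ the formula
\begin{equation}\label{Metric}
|\xi|^2=-\langle\theta_\xi s,\theta_\xi s\rangle
\end{equation}
defines a K\"ahler metric. Its potential is $-\log\Phi$, where
$\Phi=\int|\omega|^2$.

\section{Twists and collisions}

A {\em splitting} is a partition $S\cup S'$ of the indices into two sets of at
least two elements. We put $\nu_S=2$ if one of the two sets is a pair of equal
weights, and $\nu_S=1$ otherwise. Given a simple closed curve inducing the
splitting, $\tau_S\in G$ is the half twist in the first case and the Dehn
twist in the second. We distinguish three kinds of splittings.
\begin{itemize}
\item A {\em collision}: $S$ is a pair and $\mu_S<1$. We set $a_S=1-\mu_S$.
\item A {\em node}: $1<\mu_S\leq\mu_{S'}$. We set $a_S=\mu_S-1$ and
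$b_S=\mu_{S'}-1$.
\item A {\em cusp}: $\mu_S=1$.
\end{itemize}
The weights are called {\em admissible} if, besides eqn.~(\ref{Weights}), the
following hold.
\begin{enumerate}
\item[(A)] For every collision and every node, $m_S=\nu_S/a_S$ is an integer.
\item[(B)] For every collision without a resonant index in $S$, $2\gamma/a_S$
is an integer.
\item[(C)] For every node, $b_S/a_S$ is an integer greater than one.
\end{enumerate}
In this case $\Gamma$ denotes the quotient of $G$ by the normal closure of the
elements $\tau_S^{m_S}$, for all collisions and nodes.

If the points $p_i$, $i\in S$, and $j$ of the two variables $x,y$ are scaled by
a small factor $\epsilon$, then $\omega$ acquires to leading order the factor
$\epsilon^{\lambda_j}$, with
$$
\lambda_0=0,\qquad\lambda_1=1-\mu_S,\qquad\lambda_2=2(1-\mu_S+\gamma).
$$
Join the points of $S$ by a simple chain of arcs, and those of $S'$ by a
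disjoint one. Let $Y$ be the union of the $N-2$ open edges. The configurations
of two points in $Y$ form a union of {\em cells}, which are products of two
edges or triangles over one edge. A cell has {\em type} $j$ if $j$ of its two
points lie on the chain of $S$. By Poincar\'e duality each cell gives a class
in $H$.

\begin{statement}\label{Blocks}
If $\mu_S$, $\mu_{S'}$ and $\mu_S-\gamma$ are not integers, the cells form a
basis of $H$. Up to a common scalar and a common choice of sign, $\tau_S$
multiplies the cells of type $j$ by $e(\lambda_j/\nu_S)$. For an arbitrary
splitting, $\tau_S$ has the characteristic polynomial given by this rule and
satisfies $\prod_j(\tau_S-e(\lambda_j/\nu_S))=0$.
\end{statement}
The complement of the two chains is an open annulus $A$. We stratify $U$ by
the number of points in $A$ and show that the two strata other than the cells
are acyclic. The components of the first are products of an edge with $A$. The
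monodromy around $A$ is $e(-\mu_S)$ or $e(2\gamma-\mu_S)=e(\mu_{S'})$, and so
is nontrivial.

The second stratum is the two-point configuration space of $A$. It has the
homotopy type of the presentation complex of
$\langle\alpha,\sigma\mid(\alpha\sigma)^2=(\sigma\alpha)^2\rangle$. Our
character has $\chi(\alpha)=e(-\mu_S)$ and $\chi(\sigma)=-e(\gamma)\neq1$. The
Fox derivative of the relation with respect to $\alpha$ has the value
\begin{equation}\label{Fox}
(1+\chi(\alpha\sigma))(1-\chi(\sigma))=(1-e(\gamma-\mu_S))(1+e(\gamma)),
\end{equation}
which is nonzero. Hence this stratum is acyclic too, and the cells form a
basis.

The twist is obtained by turning $\epsilon$ through the angle $2\pi/\nu_S$;
for a half twist we let $S$ be the pair. This carries every cell to itself,
with the factor stated. The last assertion follows by continuity in the real
parameters, since by (\ref{Dimension}) the spaces $H$ form a vector bundle over
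them.
\ep

\begin{statement}\label{Orders}
For admissible weights $\rho$ factors through $\Gamma$. For a cusp, the
logarithm $N_S$ of the unipotent part of the Dehn twist satisfies $N_S^2=0$.
\end{statement}
For a node, condition (C) excludes $\mu_S=1+\gamma$, so the cells form a basis.
We have $\lambda_0-\lambda_1=a_S$ and $\lambda_2-\lambda_1=b_S$. By (A) and (C),
$\tau_S^{m_S}$ is a scalar.

For a collision we have $2\gamma\leq\mu_S<1$. The cells form a basis unless
$\mu_{S'}=2$, that is, unless both indices of $S$ are resonant. Furthermore
$\lambda_1=a_S$ and $\lambda_2=2a_S+2\gamma$. If no index is resonant, (A) and
(B) give the claim.

Suppose exactly one index $i\in S$ is resonant. The only cell with $c_i$ in its
closure is the unique cell of type $2$. As $\Res_i\neq0$, its kernel is spanned
by the other cells. This kernel contains $V$, and (A) suffices.

Suppose both indices $i,j\in S$ are resonant. By (\ref{Blocks}) the half twist
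is diagonalisable on $H$ with the distinct eigenvalues
$1,\,-e(-\gamma),\,e(-\gamma)$, and the last one is simple. Put
$K=\Ker(\Res_i)\cap\Ker(\Res_j)\supset V$. The half twist exchanges the
subspaces $\Ker(\Res_i)/K$ and $\Ker(\Res_j)/K$ of $H/K$. They meet in zero,
and they are nonzero by (\ref{Residues}). So two opposite eigenvalues occur on
$H/K$, and these must be $\pm e(-\gamma)$. Thus $e(-\gamma)$ does not occur on
$V$, and again (A) suffices.

For a cusp $\lambda_0=\lambda_1=0$ and $\lambda_2=2\gamma$, so the cubic in
(\ref{Blocks}) has no triple root.
\ep

We also need the size of $\Phi$ near the boundary of the Deligne--Mumford space
$\bar M$. The sign $\asymp$ means equality up to factors bounded above and
below.

\begin{statement}\label{Norm}
Let $\epsilon_S$ be local equations for the boundary divisors through a point
of $\bar M$. At most two of them belong to cusps, and for suitable real $k_S$,
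$$
\Phi\asymp\prod_S|\epsilon_S|^{k_S}
\prod_{S\ \mathrm{cusp}}\log\frac1{|\epsilon_S|}.
$$
If only the points of one set $S$ are scaled by $\epsilon$, then $\Phi\asymp1$
for a collision and $\Phi\asymp|\epsilon|^{2\lambda_1}$ for a node.
\end{statement}
Take the dual tree of the limit curve, with edges of length
$\log(1/|\epsilon_S|)$ and a half line for each marked point. The sphere is cut
into one bounded piece for each vertex and one annulus of bounded modulus for
each unit segment. The integral of $|\omega|^2$ over the pieces at two positions
$u,v$ of the tree is $\asymp\exp(-2W(u,v))$, for a continuous, piecewise linear
function $W$.

If $u$ moves away from $v$, towards a set $R$ of marked points, the slope of
$W$ is $1-\mu_R$. To see this, choose a M\"obius coordinate in which $R$ lies
inside the circle $|x|=r$, while $y$ and the other marked points lie outside.
The mass of the annulus at radius $r$ is then proportional to $r^{2-2\mu_R}$.

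The total weight is less than $3$. So the edges having weight $\geq1$ on both
sides form a segment $I$, in which only the two end edges can be cusps. Let
$I_0\subset I$ be obtained by retracting each cusp edge onto its heavier end.
If there are no such edges, $I=I_0$ is the vertex all of whose branches weigh
less than $1$.

By the rule for the slopes, $W$ is constant on the set of pairs with
$I_0\subset[u,v]\subset I$. From every other position one of the two points can
be moved so that $W$ decreases at a definite rate. Hence $\exp(-2W)$ decays
exponentially with the distance from this set. The set itself is a product of
the cusp edges, and summation gives the claim.
\ep

\section{The orbifold and its period map}

From now on the weights are admissible. Let $\bar M_\mu$ be B.~Hassett's smooth
projective moduli space of weighted stable curves \cite{Hassett}. Marked points
may coincide there if their total weight is at most $1$, and there is a
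contraction $\bar M\rightarrow\bar M_\mu$. Let $Z\subset\bar M_\mu$ be the open
set on which no cluster of coinciding points has weight exactly $1$. The
divisors in $Z\setminus M$ correspond to the collisions and the nodes. The
preimage of $\bar M_\mu\setminus Z$ in $\bar M$ is the union of the cusp
divisors.

We quote two facts on Euler integrals.

\begin{statement}[Deligne, Mostow]\label{Euler}
\begin{enumerate}
\item Let $k+1\geq3$ points of $\PP^1$ have weights in $(0,1)$ with sum $2$.
The Euler integrals over the edges of a chain through $k$ of them define a
multivalued local isomorphism $M_{0,k+1}\rightarrow\PP^{k-2}$.
\item Let $k$ points of $\C$ have total weight less than $1$, and let all their
pairs $S$ satisfy (A). Then $\C^k$, modulo translations and permutations of
equal weights, is the quotient of $\C^{k-1}$ by a finite reflection group. The
quotient map has order $m_S$ along the collision of $S$ and is unbranched away
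from the collisions.
\end{enumerate}
\end{statement}
For (1), cf.~\cite{DM}, \S3. Statement (2) is the elliptic case of
\cite{DM,Mostow}; cf.~\cite{Looijenga}, \S4.
\ep

Near a point of $Z$ we may use as coordinates the relative positions within
each cluster, the smoothing parameters $\epsilon_S$ of the nodes, and
coordinates on the stratum. For each cluster we take the chart
(\ref{Euler})(2), and for each node the coordinate $\epsilon_S^{a_S}$. This
makes $Z/\Sigma$ an effective complex orbifold $\mathcal O$, with order $m_S$
along the divisor of $S$. By van Kampen's theorem its fundamental group is
$\Gamma$.

By (\ref{Orders}) the period map is single valued on the part of a chart lying
over $M/\Sigma$. A horizontal holomorphic map into a period domain extends
across a proper analytic subset, cf.~\cite{Griffiths}, \S9. So the variation of
Hodge structure extends to every chart.

\begin{statement}\label{Immersion}
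The map $\theta$ is an isomorphism at every point of every chart of
$\mathcal O$.
\end{statement}
It is a holomorphic map between bundles of rank $d$, so it degenerates along a
divisor or nowhere. By (\ref{Torelli}) it is enough to find, on the divisor of
each collision and each node, one point at which $s$ is an immersion.

We take all $p_i$ real, with $S$ to the left of $S'$, and scale $S$ by
$\epsilon$. The normal coordinate of the chart is $w=\epsilon^{a_S}$. We use
linear forms on $V$ given by cycles. The local cohomology of $L$ vanishes at
all points of $\PP^2\setminus U$ other than the resonant $c_i$; at the
remaining $c_i$ this is eqn.~(\ref{Fox}). So a cell whose closure avoids the
resonant $c_i$ can be regularised to a compact cycle, and the period of
$\omega$ is its convergent integral over the cell. For a cell of type $j$ this
period is asymptotic to a multiple of $\epsilon^{\lambda_j}$. The multiple is
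nonzero, since the integrand has constant argument.

Let $S$ be a collision. Merging its two points gives $N-1$ weights satisfying
eqn.~(\ref{Weights}). The compact cycles of the merged configuration persist
for small $\epsilon$, and their periods converge to the merged periods. By
(\ref{Torelli}), $d-1$ ratios of such periods, with a common denominator $l_0$,
are local coordinates along the divisor. The period over a cell of type $1$,
divided by $l_0$, is asymptotic to a nonzero multiple of $w$.

Let $S$ be a node. After division by $\epsilon^{\lambda_1}$, the periods over
the cells of type $1$ converge to products of two Euler integrals. One belongs
to $S$ and an extra point of weight $2-\mu_S$, the other to $S'$ and an extra
point of weight $2-\mu_{S'}$. By (\ref{Euler})(1), ratios of these periods, with
a common denominator $l_0$, are local coordinates along the divisor.

For the normal direction we need a cell of type $0$ avoiding the resonant
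$c_i$. If $|S'|\geq4$, we take two edges with disjoint closures. Otherwise we
use $\mu_{S'}>1+\gamma>3\gamma$. If $|S'|=3$, one index is not resonant; we
place it in the middle and take the product of the two edges. If $|S'|=2$,
neither index is resonant, and we take the triangle. The period over this cell,
divided by $l_0$, is asymptotic to a nonzero multiple of
$\epsilon^{-\lambda_1}=w$.

In both cases (\ref{Norm}) shows that $|l_0(\omega)|^2/\Phi$ is bounded below.
So $l_0$ does not vanish on the limit line $V^{2,0}$, and our $d$ ratios are
affine coordinate functions composed with $s$. Their Jacobian is block
triangular and invertible.
\ep

In particular the local groups of $\mathcal O$ inject into $\Gamma$, since an
element acting trivially on $\PP(V)$ acts trivially on its chart. The universal
covering $X$ of $\mathcal O$ is therefore a manifold, and eqn.~(\ref{Metric})
defines a $\Gamma$-invariant K\"ahler metric on it.

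\begin{statement}\label{Complete}
The metric on $X$ is complete.
\end{statement}
Let $S$ be a cusp and $D_S\subset\bar M$ its divisor. The loop around $D_S$ is
central in the fundamental group of a tubular neighbourhood, intersected with
$M$. So $N_S$ is a flat endomorphism there, and the function
$$
g_S=|\langle N_Ss,s\rangle|/\langle s,s\rangle
$$
is single valued. Put $y_S=\log(1/|\epsilon_S|)$. We claim that, locally along
$D_S$,
\begin{equation}\label{CuspEstimates}
g_S\asymp1/y_S,\qquad\|N_S\|\leq C/y_S ,
\end{equation}
where the norm is the operator norm for the Hodge metric.

Consider the boundary divisors through a point of $D_S$. Those which are not
cusps have finite monodromy, since their twists lie in local groups of
$\mathcal O$. Suppose there is a second cusp $R$ among them. We pass to a finite
local covering and apply the nilpotent orbit theorem \cite{Schmid}. Since
$N_S^2=N_R^2=0$, a generator $s$ of the canonical extension of $V^{2,0}$
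satisfies
$$
\langle s,s\rangle=A+y_SB+y_RB'+y_Sy_RB'',
$$
with coefficients continuous across the boundary. Moreover
$\langle N_Ss,s\rangle$ is a nonzero constant multiple of $B+y_RB''$.

The norm of $s$ is bounded above and below by powers of logarithms, and
$\omega$ is $s$ times a unit and a monomial in the $\epsilon$'s. Comparison
with (\ref{Norm}) gives $\langle s,s\rangle\asymp y_Sy_R$. Hence $B''>0$ at the
given point, and the first estimate follows. Without a second cusp the same
argument gives $B>0$.

For the second estimate, restrict to a punctured disc transversal to $D_S$.
Period maps are uniformly Lipschitz for the Poincar\'e metric,
cf.~\cite{Schmid}. So the $k$-th power of the monodromy has bounded Hodge norm
for $k\leq y_S$. If $k$ is a multiple of the order of the semisimple part, this
power equals $1+kN_S$. Taking $k\asymp y_S$ proves eqn.~(\ref{CuspEstimates}).

At a given point choose $s$ with $\langle s,s\rangle=1$ and with derivative
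$\theta s$. Then $|dg_S(\xi)|\leq2\|N_S\|\,|\xi|$, so $\log g_S$ has bounded
gradient near $D_S$. For small $c>0$ the function $\max(0,\log(c/g_S))$ extends
by zero to a Lipschitz function on $M$, which tends to infinity at $D_S$.
Summing over the cusps and over $\Sigma$, we obtain a Lipschitz function on
$M/\Sigma$. It extends to $\mathcal O$, because the complement has real
codimension two, and the extension is proper. Thus $\mathcal O$ and $X$ are
complete.
\ep

\section{The kernels}

\begin{statement}\label{Main}
Let $N\geq5$ and let the weights be admissible.
\begin{enumerate}
\item The manifold $X$ is diffeomorphic to $\R^{2d}$, and the period map
$s:X\rightarrow\PP(V)$ is injective.
\item The kernel of $\rho$ is the normal closure of the elements
$\tau_S^{m_S}$, for the collisions and the nodes $S$.
\item The image of $\rho$ is a discrete subgroup of $PU(1+h,d)$.
\item The group $\Gamma$ is linear over $\Z$. It acts properly on $X$, and
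cocompactly if there is no cusp.
\end{enumerate}
\end{statement}
Fix $x_0\in X$ and let $v$ be a unit vector on the line $s(x_0)$. At a point
$x\in X$ write $v=v_0+v_1+v_2$ according to
$V^{2,0}\oplus V^{1,1}\oplus V^{0,2}$, and put $f(x)=|v_0|^2$. In terms of Hodge
norms,
$$
f=1+|v_1|^2-|v_2|^2 .
$$
For a unit generator $s$ we have
$df(\xi)=2\,\mbox{Re}\,(\langle\theta_\xi s,v\rangle\overline{\langle s,v\rangle})$.
By (\ref{Immersion}) the map $\xi\mapsto\theta_\xi s$ is an isometry onto
$V^{1,1}$. Therefore
\begin{equation}\label{Gradient}
|df|^2=4f\,|v_1|^2\geq4f(f-1).
\end{equation}
At a small distance $r$ from $x_0$ we have $|v_1|=r+O(r^2)$, and $|v_2|=O(r^2)$
by Griffiths transversality. So $x_0$ is a nondegenerate local minimum of $f$,
with value $1$. Let $B$ be a small ball around it, bounded by a level sphere
$f=1+\delta$.

We let $\partial B$ flow along $\mbox{grad}\,f/|df|^2$. By
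eqn.~(\ref{Gradient}) the speed is bounded, and by (\ref{Complete}) the flow
exists for all positive times. Let $X'$ be the union of $B$ with these flow
lines. It is open and diffeomorphic to $\R^{2d}$. Each set $X'\cap\{f\leq c\}$
is compact, so $X'$ is closed as well. Hence $X'=X$, the function $f$ is
proper, and $f>1$ away from $x_0$. If $s(x)=s(x_0)$, then $f(x)=1$ and so
$x=x_0$. This proves (1).

The group $\Gamma$ acts faithfully and properly on $X$, and $s$ is equivariant.
So (1) implies (2). If $\rho(g)$ stays in a compact set, $f(gx_0)$ is bounded,
which leaves finitely many $g\in\Gamma$. This proves (3).

The cohomology with coefficients in a ring of cyclotomic integers gives a
finitely generated, torsion free module $V_0$ spanning $V$. It is preserved by
$G$ up to roots of unity. Thus $\Gamma$ acts faithfully by conjugation on the
free abelian group $\End(V_0)$. Finally $Z=\bar M_\mu$ is compact if there is
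no cusp.
\ep

We list some admissible weights; an exponent denotes repetition. For $n$ equal
weights and one different weight, $G=B_n/\langle T_n\rangle$.
$$
\begin{array}{c|c|c|l}
\mu&\gamma&(1,d,h)&\Gamma\\ \hline
(1^5,2)/3&1/6&(1,3,6)&
B_5/\langle\!\langle\sigma_1^6,T_5\rangle\!\rangle\\
(3^5,5)/8&1/4&(1,3,6)&
B_5/\langle\!\langle\sigma_1^8,T_3^8,T_5\rangle\!\rangle\\
(2^5,3)/5&3/10&(1,3,6)&
B_5/\langle\!\langle\sigma_1^{10},T_3^5,T_5\rangle\!\rangle\\
(1^7)/3&1/6&(1,4,10)&
\mbox{Mod}_{0,7}/\langle\!\langle\sigma_1^6\rangle\!\rangle\\
(3^6,4)/8&3/8&(1,4,4)&
B_6/\langle\!\langle\sigma_1^8,T_3^8,T_4^4,T_5^8,T_6\rangle\!\rangle\\
(3^7,5)/10&3/10&(1,5,8)&
B_7/\langle\!\langle\sigma_1^5,T_4^5,T_5^{10},T_6^5,T_7\rangle\!\rangle
\end{array}
$$
In the first four rows the collisions are the pairs of equal weights, with
$a_S=\frac13,\frac14,\frac15,\frac13$ and $2\gamma/a_S=1,2,3,1$. The first and
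the fourth row have no nodes. The second and the third have the nodes
$(a_S,b_S)=(\frac18,\frac38)$ and $(\frac15,\frac25)$, respectively.

In the last two rows every collision contains a resonant index, and there are
no cusps. The fifth row has collisions with $a_S=\frac14,\frac18$ and the nodes
$(\frac18,\frac58)$, $(\frac14,\frac12)$. The sixth has collisions with
$a_S=\frac25,\frac15$ and the nodes $(\frac15,\frac25)$,
$(\frac1{10},\frac12)$. The values of $h$ follow from (\ref{Residues}), since
up to $2N-7$ points of a conic impose independent conditions on the forms of
degree $N-4$.

For the Jones representations we let the generators have the eigenvalues $1$
and $-q$.

\begin{statement}
The last two groups of the table are the projective images of the Jones
representations of shape $(4,2)$ at a primitive eighth root of unity and of
shape $(5,2)$ at a primitive tenth root of unity, respectively. Each is Zariski
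dense and has infinite index in the projective unitary group over the
cyclotomic integers. Each is virtually the fundamental group of a closed
aspherical K\"ahler manifold, of complex dimension $4$ and $5$, respectively.
\end{statement}
Here $n=6$ or $7$, and $q=e(-\gamma)$ has order $8$ or $10$. Since this order
exceeds $n$, the Hecke algebra is semisimple. When the $n$ equal weights are
resonant, Lawrence's module has the Jones module of shape $(n-2,2)$ as a
composition factor, and the other factors have total dimension $n$,
cf.~\cite{Lawrence,Bigelow}. The submodule $V$ has dimension $n(n-3)/2>n$, which
is the dimension of this Jones module. So the two are isomorphic. The other
primitive roots give Galois conjugate representations, with the same kernel.

By M.~Freedman, M.~Larsen and Z.~Wang \cite{FLW}, the irreducible unitary Jones
representations at $q=e(1/r)$, for $r\geq5$, $r\neq6$ and $n\geq5$, have dense
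image in the projective unitary group. This gives the Zariski density.

By (\ref{Main}) and Selberg's lemma, a subgroup of finite index in $\Gamma$ acts
freely and cocompactly on $X\simeq\R^{2d}$. So $\Gamma$ has virtual
cohomological dimension $8$ or $10$. The arithmetic group is a lattice in a Lie
group with a factor $PU(5,4)$ or $PU(9,5)$. By \cite{BorelSerre} its virtual
cohomological dimension is at least $40-4$ or $90-5$. Hence the index is
infinite.
\ep

\end{document}
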